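\documentclass{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\BB}{\mathbb B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\Zst}{\mathfrak Z^{\mathrm{st}}}
\newcommand{\bt}{\mathbf t}
\newcommand{\hG}{\widehat G}
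\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Haar}{Haar}

\title{Base change for the stable Bernstein center\\ of a quasi-split $p$-adic group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a quasi-split reductive group over a $p$-adic field. We prove that the transfer of test functions for unramified base change commutes with the stable Bernstein center, acting through the homomorphism of Fargues and Scholze. This establishes the base change conjecture of T.~Haines for that action, on all Bernstein blocks and for all $p$. We also prove the base change fundamental lemma for Bernstein centers of principal series blocks with no hypothesis on $p$ or on ramification.
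\end{abstract}

\tableofcontents

\section{Introduction}

Let $F$ be a finite extension of $\mathbb Q_p$ and $G$ a quasi-split connected reductive group over $F$. Let $F_r/F$ be the unramified extension of degree $r$, and fix a generator $\theta$ of its Galois group. We abbreviate $G(F)$ to $G$ and $G(F_r)$ to $G_r$, and write $\cH(G)$ and $\cH(G_r)$ for their Hecke algebras. The product $N_r\delta=\delta\theta(\delta)\cdots\theta^{r-1}(\delta)$ induces the norm map $\mathscr N$ from stable $\theta$-conjugacy classes in $G_r$ to stable conjugacy classes in $G$.

\begin{defn}
We say that $\phi\in\cH(G_r)$ and $f\in\cH(G)$ are associated if, for every strongly regular $\gamma\in G$, the stable orbital integral $\SO_\gamma(f)$ equals $\SO_{\delta\theta}(\phi)$ when $\gamma=\mathscr N\delta$, and is zero when $\gamma$ is not a norm.
\end{defn}

The identities at singular semisimple elements are consequences of these; see \cite[Proposition 7.2]{Clo90} and \cite{Lab99}.

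Associated pairs were produced by Kottwitz for unit elements \cite{Kot86}, by Clozel and Labesse for spherical Hecke algebras \cite{Clo90,Lab90}, and by Haines for the centers of parahoric Hecke algebras and of depth zero principal series blocks \cite{Hai09,Hai12}. S.~Li \cite{Li26} treated principal series blocks of any depth, for $G$ unramified and $p$ prime to the order of the absolute Weyl group. Analogues over function fields are in \cite{BI26,Jia26}.

These theorems are evidence for a conjecture about all blocks at once. Let $\Zst(G)$ be the stable Bernstein center, the ring of regular functions on the variety of semisimple Langlands parameters of $G$. Restriction of parameters to $W_{F_r}$ gives a homomorphism $b_r:\Zst(G_r)\to\Zst(G)$.

\begin{conj}[{Haines \cite[Conjecture 6.2.3]{Hai14}}]\label{conj}
Convolution with $Z_r\in\Zst(G_r)$ on $\cH(G_r)$ and with $b_r(Z_r)$ on $\cH(G)$ carries associated pairs to associated pairs.
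\end{conj}

Scholze proved this for $\mathrm{GL}_n$ \cite[Theorem C]{Sch13}. For a general group, the statement requires a homomorphism from $\Zst(G)$ to the Bernstein center $\fZ(G)$. Haines obtained one from a conjectural form of the local Langlands correspondence, called LLC+. Fargues and Scholze \cite{FS} have since constructed such a homomorphism $\Psi_G$ unconditionally. We write $Z*f$ for $\Psi_G(Z)*f$. Our main theorem is the conjecture in this form.

\begin{thm}\label{main}
Let $G$ be any quasi-split group over $F$, and let $p$ and $r$ be arbitrary. If $\phi\in\cH(G_r)$ and $f\in\cH(G)$ are associated, then so are $Z_r*\phi$ and $b_r(Z_r)*f$, for every $Z_r\in\Zst(G_r)$.
\end{thm}

Combining this with Kottwitz's theorem on unit elements \cite{Kot86} gives a fundamental lemma at arbitrarily deep level.

\begin{cor}
Let $\mathcal G$ be a smooth affine model of $G$ over $\cO_F$ with connected fibers. Give $K=\mathcal G(\cO_F)$ and $K_r=\mathcal G(\cO_{F_r})$ volume one. Then $Z_r*1_{K_r}$ and $b_r(Z_r)*1_K$ are associated for every $Z_r\in\Zst(G_r)$.
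\end{cor}

Our second result concerns the ordinary Bernstein center. It contains the main theorem of \cite{Li26}, and here $F_r/F$ may be any cyclic extension. Let $B=TU$ be a Borel subgroup, and let ${}^0T\subset T$ and ${}^0T_r\subset T_r$ be the maximal compact subgroups. Fix a smooth character $\chi$ of ${}^0T$ and put $\chi_r=\chi\circ N_r$. Let $\Sigma$ be the finite set of characters $\chi'$ of ${}^0T$ with $\chi'\circ N_r=\chi_r$. Types are not always available, so we characterize the unit elements by their traces. We call $(e_r,e)\in\cH(G_r)\times\cH(G)$ a \emph{unit pair} for $\chi$ if
\begin{equation}\label{unit}
\tr(e_rI_\theta\mid\Pi)=\tr(I_\theta\mid\Pi_U^{\chi_r}),\qquad
\tr(e\mid\pi)=\sum_{\chi'\in\Sigma}\dim\pi_U^{\chi'}
\end{equation}
for all irreducible $\pi$ and all irreducible $\theta$-stable $\Pi$ with intertwiner $I_\theta$. Subscripts denote Jacquet modules and superscripts denote isotypic parts.

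\begin{thm}\label{ps}
Let $G$ be quasi-split, $F_r/F$ cyclic and $p$ arbitrary. Unit pairs $(e_r,e)$ exist for every $\chi$. Suppose that $Z_r\in\fZ(G_r)$ and $Z\in\fZ(G)$ satisfy $Z(i_B^G\xi)=Z_r(i_{B_r}^{G_r}(\xi\circ N_r))$ for all characters $\xi$ of $T$ extending a member of $\Sigma$. Then $Z_r*e_r$ and $Z*e$ are associated.
\end{thm}

\noindent\textbf{Scope.} Neither theorem assumes any form of the local Langlands conjecture. If $G$ and $G_r$ satisfy LLC+ for correspondences that semisimplify to those of \cite{FS}, then Theorem \ref{main} is Conjecture \ref{conj} as originally formulated. We do not prove Theorem \ref{main} for ramified cyclic extensions, nor the conjecture of \cite{Hai14} for general twisted endoscopy.

\medskip
The closest earlier result on $\Psi_G$ is due to Hansen \cite{Han26}: its image preserves stability and commutes with transfer to extended pure inner forms. We use this theorem. Feng \cite{Fen} proved a compatibility with cyclic base change of prime degree $\ell$ for coefficients of characteristic $\ell$. Cotner and Feng \cite{CF26} deduced results in characteristic zero for tame cuspidal representations and large prime degree. For many classical groups, $\Psi_G$ has been compared with the classical correspondence; see \cite{DHKZ26}.

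The proof of Theorem \ref{main} starts from the idea of \cite{Kot86}. An element $\delta\theta$ gives two commuting semilinear operators, hence an action of $\Z^2$, and a change of basis in $\Z^2$ turns twisted conjugacy into ordinary conjugacy. We perform this change of basis on the Fargues--Fontaine curve, allowing one of the operators to have poles. It then intertwines the excursion operators for $F_r$ and for $F$, up to an extra commuting operator $s$. We show that $s$ is unipotent on the stable part. Twisted character theory then removes the resulting nilpotent error.

Several ingredients are borrowed. The operator $s$ is modeled on the partial Frobenius of Drinfeld and V.~Lafforgue \cite{Laf18}, and on its interpretation by categorical traces in \cite{GKRV}. The inertia stack of $\Bun_G$ was used to study characters in \cite{HKW}. Hecke eigenvalue equations were used to detect stability in \cite{Fu,KV,Han26}. Theorem \ref{ps} is much easier. It rests on the compatibility of transfer with Jacquet modules, due to Hiraga \cite{Hir04} and, in the twisted case, Xu \cite[Appendix C]{Xu17}.

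Sections \ref{s:not} and \ref{s:center} fix notation and state the results we quote. Section \ref{s:red} reduces Theorem \ref{main} to cuspidal functions. Section \ref{s:shintani} carries out the change of basis, and Section \ref{s:s} studies $s$. Theorem \ref{main} is proved in Section \ref{s:end} and Theorem \ref{ps} in Section \ref{s:ps}.

\section{Basic notation}\label{s:not}

Let $q$ be the order of the residue field of $F$. Let $\breve F$ be the completed maximal unramified extension, with Frobenius $\sigma$, and let $I_F\subset W_F$ be the inertia and Weil groups. Choose integers $j,u,v$ with
\[\theta=\sigma^j|_{F_r},\qquad ur+vj=1.\]
Fix a prime $\ell\ne p$ and an isomorphism $\overline{\mathbb Q}_\ell\cong\C$, and use the positive square roots of $q$ and $q^r$. We denote by $\cO$ the ring of integers of a sufficiently large finite extension of $\mathbb Q_\ell$, and put $\Lambda=\cO/\ell^n$ for a variable $n\ge1$. The index $b$ runs over the basic classes of the Kottwitz set $B(G)$, and $G_b$ is the corresponding inner form.

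Let $\fc=G/\!/G$ be the adjoint quotient. Elements of $G_b$ have images in $\fc(F)$, and so do elements of $G_r$, through the norm. An element is called strongly regular, or elliptic, if its image is that of a strongly regular, or strongly regular elliptic, element of $G$. For a strongly regular $c\in\fc(F)$, we write $\SO_c$ for the sum, without signs, of the (twisted) orbital integrals over the classes above $c$. On each (twisted) centralizer we use the measure giving the maximal compact subgroup volume one. Thus $\phi$ and $f$ are associated exactly when $\SO_c(\phi)=\SO_c(f)$ for all such $c$.

Let $\cI(G_r)$ be the space of coinvariants of $\cH(G_r)$ under $\theta$-conjugation, and define $\cI(G_b)$ using ordinary conjugation. Let $\mathcal{SI}(G)$ be the quotient of $\cH(G)$ by the common kernel of the $\SO_c$. A function is \emph{cuspidal} if its (twisted) orbital integrals vanish at all strongly regular elements that are not elliptic.

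\section{The stable Bernstein center and transfer}\label{s:center}

\subsection{Excursion operators}

We identify $\Zst(G)$ with the ring of invariant functions on the scheme $Z^1(W_F,\hG)$ over $\C$; see \cite[\S6]{DHKM}. Fix a finite quotient $Q$ of $W_F$ through which it acts on $\hG$.

An \emph{excursion datum} for a group $\mathcal W\to Q$ consists of a finite set $I$, a representation $V$ of $(\hG\rtimes Q)^I$, vectors $x\in V$ and $x^*\in V^\vee$ fixed by the diagonal $\hG$, and elements $(w_i)\in\mathcal W^I$. Its \emph{excursion function} is
\[\lambda\longmapsto\langle x^*,(\lambda(w_i))_{i}\,x\rangle .\]
For $\mathcal W=W_F$ or $W_{F_r}$, these functions separate semisimple parameters. The map $b_r$ sends the function of a datum for $W_{F_r}$ to the function of the same datum viewed in $W_F$.

\begin{thm}[{\cite[\S\S IX.2, IX.5--IX.7]{FS}}]\label{FS}
The homomorphism $\Psi_G$ sends an excursion function to the endomorphism
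\[\mathrm{id}\xrightarrow{x}T_V\xrightarrow{(w_i)}T_V\xrightarrow{x^*}\mathrm{id}\]
of the identity functor on sheaves on $\Bun_G$, restricted to the trivial stratum. Here $T_V$ is the Hecke operator. For data defined over $\cO$, the construction is defined over $\cO$ and commutes with change of coefficients. On the stratum of a basic $b$, the same endomorphism acts through $\Psi_{G_b}$. The maps $\Psi_G$ are compatible with products of groups and with normalized parabolic induction.
\end{thm}

We say that a (twisted) invariant distribution $\Theta$ \emph{has parameter} $\lambda$ if $\Theta(Z*f)=Z(\lambda)\Theta(f)$ for all $Z$ in the stable Bernstein center and all $f$.

\subsection{Results from harmonic analysis}

The following facts hold for any cyclic extension $F_r/F$. Parts (b) and (c) also hold for ordinary conjugation on $G_b$.

\begin{thm}\label{HA}
\begin{enumerate}
\item[(a)] \textup{(\cite{Lab99,Wal97})} There are maps $\bt:\cI(G_r)\to\mathcal{SI}(G)$ and $\bt_b:\cI(G_b)\to\mathcal{SI}(G)$ preserving every $\SO_c$. The map $\bt$ commutes with constant terms. If $\Theta$ is a stable virtual character of $G$, then $\Theta\circ\bt$ is represented by the function $\Theta\circ\mathscr N$.
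\item[(b)] \textup{(\cite{Kaz86,KR00,HL17})} A function is zero in $\cI(G_r)$ if and only if its strongly regular twisted orbital integrals vanish, if and only if its twisted traces vanish.
\item[(c)] \textup{(\cite{Art93,MW18})} The space of elliptic tempered twisted virtual characters has a basis $\{\Theta_\tau\}$ whose members remain linearly independent on cuspidal functions. Each $\Theta_\tau$ involves only constituents of one representation induced from a discrete series.
\item[(d)] \textup{(\cite{Art96})} An element of $\mathcal{SI}(G)$ is zero if it is killed by all $i_M^G\Theta_M$, where $M$ is a standard Levi subgroup and $\Theta_M$ is a stable elliptic tempered virtual character of $M$.
\item[(e)] \textup{(\cite[Chapter XI]{MW16})} If $\Theta$ is a stable elliptic tempered virtual character of $G$, then $\Theta\circ\bt$ is a finite linear combination of the $\Theta_\tau$.
\end{enumerate}
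\end{thm}

By (b) and parabolic descent, a function is cuspidal if and only if its traces vanish on all properly induced (twisted) representations. Hence the Bernstein center preserves cuspidal functions. By (c), each $\Theta_\tau$ has a parameter $\lambda_\tau$.

\begin{thm}[{Hansen \cite[Theorems 1.1 and 1.4]{Han26}}]\label{Hansen}
The action of $\Zst(G)$ on $\cH(G)$ descends to $\mathcal{SI}(G)$. If a stable tempered virtual character $\Theta$ of $G$ has parameter $\lambda$, then $\Theta\circ\bt_b$ has parameter $\lambda$ for every basic $b$.
\end{thm}

\section{Reduction to cuspidal functions}\label{s:red}

Sections \ref{s:shintani}--\ref{s:end} are devoted to the following statement.

\begin{prop}\label{key}
Let $Z_r\in\Zst(G_r)$ be an excursion function and put $Z=b_r(Z_r)$. There is an integer $N\ge1$ such that
\[(\Theta\circ\bt)\bigl((Z_r-Z(\lambda))^N*\phi\bigr)=0\]
for every cuspidal $\phi\in\cH(G_r)$ and every stable tempered virtual character $\Theta$ of $G$ with parameter $\lambda$.
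\end{prop}

\begin{lemma}\label{reduction}
Proposition \ref{key}, for $G$ and its standard Levi subgroups, implies Theorem \ref{main}.
\end{lemma}

\begin{proof}
Let $\Theta$ be stable elliptic tempered with parameter $\lambda$. By Theorem \ref{HA}(e) we may write $\Theta\circ\bt=\sum a_\tau\Theta_\tau$. The proposition says that
\[\sum_\tau a_\tau\bigl(Z_r(\lambda_\tau)-Z_r(\lambda|_{W_{F_r}})\bigr)^N\Theta_\tau\]
vanishes on cuspidal functions. By Theorem \ref{HA}(c), every coefficient is zero. Varying $Z_r$, we get $\lambda_\tau=\lambda|_{W_{F_r}}$ whenever $a_\tau\ne0$. So $\Theta\circ\bt$ has parameter $\lambda|_{W_{F_r}}$.

Any stable elliptic tempered virtual character is a finite sum of elliptic ones with distinct parameters. Each summand is obtained from the sum by applying an element of $\Zst(G)$, so it is stable by Theorem \ref{Hansen}. The same holds for each standard Levi subgroup $M$. In Theorem \ref{HA}(d) it therefore suffices to use the characters $\Theta=i_M^G\Theta_M$ for which $\Theta_M$ has a parameter.

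Such a $\Theta$ has a parameter $\lambda$, and $\Theta\circ\bt$ is induced from the transfer of $\Theta_M$. By the first paragraph for $M$ and Theorem \ref{FS}, $\Theta\circ\bt$ has parameter $\lambda|_{W_{F_r}}$. If $\phi$ and $f$ are associated and $Z_r\in\Zst(G_r)$ is arbitrary, then
\[\Theta(\bt(Z_r*\phi))=Z_r(\lambda|_{W_{F_r}})\,\Theta(f)=\Theta(b_r(Z_r)*f).\]
Hence $\bt(Z_r*\phi)=b_r(Z_r)*f$ in $\mathcal{SI}(G)$.
\end{proof}

\section{Shintani descent on the Fargues--Fontaine curve}\label{s:shintani}

All v-stacks are over $\overline{\mathbb F}_q$, and sheaves are \'etale sheaves of $\Lambda$-modules. Representations of $\hG\rtimes Q$ are finite free over $\cO$. We use the functors $f_!$ for stacks constructed in \cite{GHW}; see also \cite[\S4]{HKW} and \cite{HM}. Modifications are tacitly bounded by the support of the Satake sheaf in use.

\subsection{Test functions as cohomology classes}\label{ss:C}

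Let a unimodular locally pro-$p$ group $J$ act on a locally profinite space $M$, and put $\cX=[M/J]$. For a $\Z[1/p]$-algebra $R$, let $\Haar(J,R)$ be the free rank one module of $R$-valued Haar measures, and set
\[C(\cX,R)=\bigl(C_c^\infty(M,R)\otimes_R\Haar(J,R)\bigr)_J .\]
This is the colimit of the modules $C^\infty(M',K)$ of $K$-invariant locally constant $R$-valued functions on $M'$, taken over the representable \'etale maps $[M'/K]\to\cX$ with $M'$ profinite and $K$ pro-$p$. Here $K$ is given volume one, and the transition maps are sums over fibers.

Hence $C(\cX,R)$ depends only on the stack $\cX$. It extends to disjoint unions, is covariant for open immersions and commutes with extension of $R$. For $R=\Lambda$ it is $H^0_c(\cX,\Lambda)$; compare \cite[\S4.2]{HKW}.

For a closed orbit with unimodular stabilizer $J_z$, restriction to the orbit gives a map
\[C(\cX,R)\to C([*/J_z],R)=\Haar(J_z,R).\]
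This map is the orbital integral. Orbital integrals are therefore intrinsic to $\cX$ as well.

We write $\cI(G_r,R)$ and $\cI(G_b,R)$ for $C(\cX,R)$ when $\cX$ is the quotient of the group by (twisted) conjugation. In this section and the next two, Haar measures on $G_r$ and $G_b$ give volume one to some open pro-$p$ subgroup. This normalization does not affect Proposition \ref{key}.

\subsection{Operators with poles}

For a perfectoid space $S$, let $Y_S$ be the space of \cite[\S II.1]{FS}. Let $\sigma$ denote its Frobenius, normalized so that transport of structure is $\sigma$ on $\breve F$. Since $F_r/F$ is unramified, the Fargues--Fontaine curve of $F_r$ is $Y_S/\sigma^{r\Z}$. So $\Bun_r:=\Bun_{G_{F_r}}$ classifies $G$-bundles $\cE$ on $Y_S$ with a $\sigma^r$-linear automorphism $\alpha$.

The diamond $\BB=\Spd\breve F$ classifies degree one divisors on $Y_S$. Put $\Div_r=\BB/\sigma^{r\Z}$, and let $\wt\BB$ be the diamond of the completed algebraic closure of $F$. The group $W_F$ acts on $\wt\BB$, with $\wt\BB/I_F=\BB$ and $\wt\BB/W_{F_r}=\Div_r$. Define $d:W_F\to\Z$ by requiring $w$ to act on $\BB$ as $\sigma^{d(w)}$.

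For a finite set $I$, let $\pi:\cM_I^{r,j}\to\Div_r^I$ classify the following data:
\begin{itemize}
\item legs $(D_i)_{i\in I}$ and a point $(\cE,\alpha)$ of $\Bun_r$;
\item a modification $\beta:\sigma^j_*\cE\dashrightarrow\cE$ at the legs, commuting with $\alpha$.
\end{itemize}
Completion along the legs gives a map $\epsilon$ to the local Hecke stack. A representation $V$ of $(\hG\rtimes Q)^I$ gives a Satake sheaf $\cS_V$ there, and we put
\[\mathscr H_I^{r,j}(V)=R^0\pi_!\,\epsilon^*\cS_V .\]

The definition also applies to the pair $(1,0)$. The stack $\cM:=\cM_\emptyset^{1,0}$ is the inertia stack of $\Bun_G$. Its semistable locus is the open substack
\[\cM^{\mathrm{ss}}=\coprod_b[G_b/G_b].\]
Similarly, the locus in $\cM_\emptyset^{r,j}$ where $(\cE,\alpha)$ is trivial is the open substack $[G_r/_\theta G_r]$. There $\alpha=\sigma^r$ and $\beta=\delta\sigma^j$ with $\delta\in G_r$.

\begin{lemma}\label{exc}
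\begin{enumerate}
\item[(a)] The pullback of $\mathscr H_I^{r,j}(V)$ to $\wt\BB^I$ is constant. Its module of sections $H_I^{r,j}(V)$ carries an action of $W_{F_r}^I$. These modules are functorial in $V$, linear over $\Rep(Q^I)$, and compatible with fusion along every map of finite sets.
\item[(b)] Let $Z_r$ be the function of an excursion datum for $W_{F_r}$ defined over $\cO$. Extension by zero $\cI(G_r,\Lambda)\to H_\emptyset^{r,j}$ intertwines convolution by $Z_r$ with the operator $x^*\circ(w_i)\circ x$. For the pair $(1,0)$, the same holds for each map $\cI(G_b,\Lambda)\to H_\emptyset^{1,0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathscr R$ be the $!$-pushforward of $\Lambda$ along $(\sigma^j_*,\mathrm{id}):\Bun_r\to\Bun_r\times\Bun_r$. Let $T_V$ act in the first variable, as a Hecke operator for the group $G_{F_r}\times G_{F_r}$. If $\Delta$ is the diagonal of $\Bun_r$, then base change identifies $\pi_!\epsilon^*\cS_V$ with the $!$-pushforward of $\Delta^*T_V(\mathscr R)$ to $\Div_r^I$.

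By \cite[Corollary IX.2.3]{FS}, $T_V(\mathscr R)$ is pulled back from $\Bun_r^2\times[*/W_{F_r}^I]$. Another base change gives the constancy in (a). The remaining properties in (a) are inherited from $T_V$.

The operator in (b) is obtained by applying $H^0_c(\Bun_r,\Delta^*(-))$ to the excursion endomorphism of $\mathscr R$. Let $\iota$ be the open immersion of the square of the trivial stratum. By naturality, the excursion endomorphism commutes with $\iota_!\iota^*\mathscr R\to\mathscr R$. Now $\iota^*\mathscr R=C_c^\infty(G_r,\Lambda)$, on which the first factor acts by the left regular representation. By Theorem \ref{FS}, the endomorphism acts on it by $\phi\mapsto Z_r*\phi$. This proves the first assertion of (b). For the second, use the square of the stratum of $b$.
\end{proof}

\subsection{The change of basis}

Let $\Gamma$ be the free abelian group on $\alpha,\beta$, written multiplicatively. Define $d:\Gamma\to\Z$ by $d(\alpha)=r$ and $d(\beta)=j$. A second basis of $\Gamma$ is
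\begin{equation}\label{basis}
\alpha_0=\alpha^u\beta^v,\qquad s=\beta^r\alpha^{-j}.
\end{equation}
It satisfies $d(\alpha_0)=1$, $d(s)=0$ and $\alpha=\alpha_0^rs^{-v}$. We use the letters $(\alpha_0,s)$ for the two operators classified by $\cM_I^{1,0}$.

Let $\cU_I\subset\BB^I$ be the open locus where $D_i\cap\sigma^kD_{i'}=\emptyset$ for all $i,i'$ and all $k\ne0$. It contains the diagonal. Let $\cU_I^\circ\subset\cU_I$ be the open locus where the $D_i$ are moreover pairwise disjoint.

For an $S$-point of $\cU_I$, put $D=\sum D_i$ and $Y^\circ=Y_S\setminus\bigcup_k\sigma^kD$. Let $\cP_I\to\cU_I$ classify:
\begin{itemize}
\item a $G$-bundle $\cE^\circ$ on $Y^\circ$ with an action of $\Gamma$, where $g$ acts $\sigma^{d(g)}$-linearly;
\item an extension $L$ of $\cE^\circ$ to $Y^\circ\cup D$, such that $s$ is meromorphic along $D$.
\end{itemize}
An element $g\in\Gamma$ carries $L$ to an extension $gL$ across $\sigma^{d(g)}D$.

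\begin{prop}\label{glue}
Restriction of bundles defines isomorphisms
\[\cM_I^{r,j}\times_{\Div_r^I}\cU_I\;\cong\;\cP_I\;\cong\;\cM_I^{1,0}\times_{\Div_1^I}\cU_I .\]
Under both, $\epsilon$ becomes the modification $sL\dashrightarrow L$, completed along $D$.
\end{prop}

\begin{proof}
The second isomorphism is the case $(r,j)=(1,0)$ of the first. Since $j$ is prime to $r$, the map $d$ is a bijection from
\[\Gamma'=\{\alpha^m\beta^k:m\in\Z,\ 0\le k<r\}\]
to $\Z$. The divisors $\sigma^kD$ are disjoint and form a locally finite family. So the open sets $Y^\circ\cup\sigma^kD$ cover $Y_S$, and any two of them meet in $Y^\circ$.

Given a point of $\cP_I$, glue the extensions $gL$ for $g\in\Gamma'$ to a bundle $\cE$ on $Y_S$. As $\alpha\Gamma'=\Gamma'$, the operator $\alpha$ extends to an automorphism of $\cE$. For $g=\alpha^m\beta^k$ with $k<r-1$ we have $\beta g\in\Gamma'$, so $\beta$ is an isomorphism along $\sigma^{d(\beta g)}D$. For $k=r-1$ we have $\beta g=\alpha^{m+j}s$. Along $\sigma^{r(m+j)}D$, the map $\beta$ is therefore the modification $\alpha^{m+j}sL\dashrightarrow\alpha^{m+j}L$. We obtain a point of $\cM_I^{r,j}$, and taking $m=-j$ gives the stated description of $\epsilon$.

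Conversely, let $(\cE,\alpha,\beta)$ be a point of $\cM_I^{r,j}$, and let $L$ be the restriction of $\cE$ to $Y^\circ\cup D$. The operator $\alpha$ is an isomorphism everywhere, and $\beta$ is one along $\sigma^{kj}D$ for $0<k<r$. Hence $\cE$ agrees with $gL$ along $\sigma^{d(g)}D$ for all $g\in\Gamma'$. The operator $s$ is meromorphic because $\beta$ is. The two constructions are thus mutually inverse.
\end{proof}

The Satake sheaves for $G$ and for $G_{F_r}$ attached to $V$ have the same pullback over $\cU_I$, by their construction in \cite[\S\S VI.9--VI.11]{FS}. So the proposition identifies $\mathscr H_I^{r,j}(V)$ with $\mathscr H_I^{1,0}(V)$ over $\cU_I$. To compare the Weil group actions we need one more lemma. A tilde will denote preimages in $\wt\BB^I$.

\begin{lemma}\label{conn}
Every open subset of $\wt\BB^I$ containing $\wt\cU_I^\circ$ is connected.
\end{lemma}

\begin{proof}
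The space $\wt\BB^I$ is connected by \cite[Theorem 19.5]{Sch17}. The subset $\wt\cU_I^\circ$ is the preimage of the complement of the union $i:\mathcal Z\hookrightarrow\Div_1^I$ of the partial diagonals. This union is stratified by cohomologically smooth strata of positive codimension. So $i^!\mathbb F_\ell$ lies in degrees at least $2$, as in the proof of \cite[Proposition VI.9.3]{FS}. Therefore, for $P$ \'etale over $\Div_1^I$, removing the preimage of $\mathcal Z$ does not change $H^0(P,\mathbb F_\ell)$.

It follows that $\wt\cU_I^\circ/K$ is connected and dense in $\wt\BB^I/K$ for every open subgroup $K\subset I_F^I$. In particular $\cU_I^\circ$ is connected and $\wt\cU_I^\circ$ is dense.

Let $A\subset\wt\cU_I^\circ$ be open and closed. For $g\in I_F^I$, the symmetric difference of $A$ and $gA$ has open and closed image in $\cU_I^\circ$. So it is empty as soon as it misses one fiber. The intersection of $A$ with a fixed fiber is stable under some open subgroup $K$, and hence so is $A$. Thus $A$ comes from $\wt\cU_I^\circ/K$, and is empty or everything. This shows that $\wt\cU_I^\circ$ is connected, and the lemma follows by density.
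\end{proof}

Put $\wt W=\{(w,g)\in W_F\times\Gamma:d(w)=d(g)\}$, mapping to $Q$ through $W_F$. We regard $s$ as the central element $(1,s)$. There are embeddings of $W_F$ and of $W_{F_r}$ into $\wt W$, given by
\[\iota_1(w)=(w,\alpha_0^{d(w)}),\qquad\iota_r(w)=(w,\alpha^{d(w)/r}).\]
We have $\wt W=\iota_1(W_F)\times s^{\Z}$, and by \eqref{basis},
\begin{equation}\label{defect}
\iota_r(w)=\iota_1(w)\,s^{-v\,d(w)/r}\qquad(w\in W_{F_r}).
\end{equation}

\begin{prop}\label{Wtilde}
There are identifications $H_I^{r,j}(V)=H_I^{1,0}(V)=:H_I(V)$, compatible with fusion and with the maps $x$ and $x^*$. The module $H_I(V)$ has an action of $\wt W^I$ that is functorial in $V$, linear over $\Rep(Q^I)$ and compatible with fusion. Its restrictions along $\iota_r$ and $\iota_1$ are the two actions of Lemma \ref{exc}.
\end{prop}

\begin{proof}
Proposition \ref{glue} gives an isomorphism of constant sheaves on $\wt\cU_I$, which is connected. Hence it gives an isomorphism of modules, and this isomorphism can be computed at any point of $\wt\cU_I$. Being defined by restriction of bundles, the isomorphisms of stacks commute with repeating legs and with adding legs. This gives the compatibility with fusion. The maps $x$ and $x^*$ come from maps of Satake sheaves over the diagonal $\wt\BB\subset\wt\cU_I$, so they also agree.

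Over $\cU_I^\circ$, the datum $L$ is a collection of extensions $L_i$ across the $D_i$. Let $(g_i)\in\Gamma^I$ fix $\cE^\circ$ and act by
\[(D_i,L_i)\longmapsto(\sigma^{d(g_i)}D_i,\;g_iL_i).\]
Since $\Gamma$ is commutative, $g_i$ identifies $sL_i\dashrightarrow L_i$ with $sg_iL_i\dashrightarrow g_iL_i$. So the map to the local Hecke stack over $\Div_1^I$ is invariant, and $\epsilon^*\cS_V$ is equivariant, functorially in $V$. Thus $\wt W^I$ acts on the sections of $\mathscr H_I^{1,0}(V)$ over $\wt\cU_I^\circ$. By Lemma \ref{conn}, these sections form the module $H_I(V)$. The action is $\Rep(Q^I)$-linear, because representations of $Q^I$ give local systems on $\Div_1^I$.

Replacing $D_i$ by $\sigma^rD_i$ does not change a point $(\cE,\alpha,\beta)$ of $\cM_I^{r,j}$. In $\cP_I$ it replaces $L_i$ by $\alpha L_i$. So the descent datum to $\Div_r^I$ is the action of $(\alpha^{\Z})^I$. Likewise the descent datum of $\cM_I^{1,0}$ is the action of $(\alpha_0^{\Z})^I$. This proves the last assertion.

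It remains to check equivariance of fusion along a map $\zeta:I\to I'$. For $\iota_1(W_F)$ this is Lemma \ref{exc}(a). For $s$, fix $i'\in I'$ and put $I_1=\zeta^{-1}(i')$. Consider the open part of $\cU_I$ where the legs in $I_1$ are disjoint from the other legs. Over it there is an automorphism of $\cP_I$ which replaces $L$ by $sL$ along $\sum_{i\in I_1}D_i$ only, and it acts on $\epsilon^*\cS_V$ as above. Over $\cU_I^\circ$ it is the product of the copies of $s$ indexed by $I_1$. Its pullback to $\cU_{I'}^\circ$ is the copy of $s$ indexed by $i'$. By Lemma \ref{conn}, these two operators on $H_I(V)$ coincide.
\end{proof}

Put $H=H_\emptyset=H^0_c(\cM,\Lambda)$. Let $\mathscr E$ be the excursion algebra over $\cO$ of the abstract group $\wt W$. It is the colimit, over maps to $\wt W$ from finitely generated free groups, of the rings of invariant functions on their cocycle schemes.

The relations among excursion operators are formal consequences of the properties listed in Proposition \ref{Wtilde}. See \cite[\S10]{Laf18}, and \cite[\S VIII.4]{FS} for the argument with integral coefficients. So the commutative ring $\mathscr E$, which does not depend on $n$, acts on $H$ for every $n$.

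\subsection{Descent of test functions}

Let $G_r^{c}\subset G_r$ be the set of $\delta$ for which all eigenvalues of $\Ad(N_r\delta)$ are units. It is open, closed and stable under $\theta$-conjugation, and it contains the elliptic elements. Let $1_c$ be its characteristic function.

\begin{lemma}\label{kappa}
The isomorphism $\cM_\emptyset^{r,j}\cong\cM$ maps $[G_r^c/_\theta G_r]$ onto an open substack of $\cM^{\mathrm{ss}}$. For $R=\cO,\Lambda,\C$, let
\[\kappa:1_c\,\cI(G_r,R)\longrightarrow\bigoplus_b\cI(G_b,R)\]
be extension by zero. For $R=\C$, the map $\kappa$ preserves cuspidality, and $\sum_b\bt_b\bigl((\kappa\phi)_b\bigr)=\bt(\phi)$.
\end{lemma}

\begin{proof}
At the point $\delta$ we have $s=N_r\delta$ and $\alpha_0=b'\sigma$ for some $b'\in G_r$. The relation $\alpha_0^r=s^v\alpha$ reads $(b'\sigma)^r=(N_r\delta)^v\sigma^r$. If $\delta\in G_r^c$, the adjoint isocrystal of $b'$ therefore has slope zero, and $b'$ is basic.

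The immersion commutes with the maps to $\fc(F)$, since both maps are given by the invariants of $s$. By \S\ref{ss:C}, an orbital integral of $\kappa\phi$ at a strongly regular point is the twisted orbital integral of $\phi$ at its preimage. It is zero if there is no preimage. Both remaining assertions follow, the second by summing over the points above a given $c\in\fc(F)$.
\end{proof}

\section{The extra generator on the stable part}\label{s:s}

\subsection{Traces of Hecke operators}

Let $V$ be a representation of $\hG\rtimes Q$ of pure parity $|V|\in\Z/2$, the parity of a weight $\mu$ being $\langle2\rho,\mu\rangle$. Every representation is a sum of two such. Let $\tau_V\in\mathscr E$ be given by the datum
\[\bigl(\{1,2\},\ V\boxtimes V^\vee,\ \mathrm{coev},\ \mathrm{ev},\ (1,s)\bigr).\]
It is the function $\lambda\mapsto\tr(\lambda(s)\mid V^\vee)$.

We compute $\tau_V$ in the $2$-category of kernels over the geometric point $\wt\BB$; see \cite[\S IV.2.3]{FS} and \cite[\S4]{HM}. A $1$-morphism $X\to X'$ is a complex on $X\times X'$, and composition is convolution. For $K:X\to X$ put $\Tr(K)=R\Gamma_c(X,\Delta^*K)$. In particular $H=H^0\Tr(\mathrm{id}_{\Bun_G})$. A $1$-morphism $K:X\to X'$ with a right adjoint $K^R$ induces a map
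\[K_\#:\Tr(\mathrm{id}_X)\to\Tr(K^RK)\cong\Tr(KK^R)\to\Tr(\mathrm{id}_{X'}),\]
and $(K'K)_\#=K'_\#K_\#$. This is the usual functoriality of traces \cite{BZN,GKRV}. For an open immersion, the induced map is extension by zero.

Let $K_V$ be the kernel of $T_V$. It has the right adjoint $K_{V^\vee}$, with unit $\mathrm{coev}$ and counit $\mathrm{ev}$. Taking invariants of the automorphism gives a map $\cM\to\underline{\fc(F)}$. Through it, $H$ is a module over the ring of locally constant functions on $\fc(F)$.

\begin{lemma}\label{tau}
On $H$ we have $\tau_V=(-1)^{|V|}(K_V)_\#$. This operator commutes with the characteristic function $1_\Omega$ of every open and closed subset $\Omega\subset\fc(F)$.
\end{lemma}

\begin{proof}
Let $\mathcal N\to\Div_1^2$ classify diagrams
\[\cE\overset{g_1}{\dashrightarrow}\cE'\overset{g_2}{\dashrightarrow}\cE\]
of $G$-bundles on the curve of $F$, where $g_i$ is a modification at $D_i$. It carries the sheaf $\cS=g_1^*\cS_V\otimes g_2^*\cS_{V^\vee}$. There are two proper maps $m,m':\mathcal N\to\cM_{\{1,2\}}^{1,0}$, with values $(\cE,g_2g_1)$ and $(\cE',g_1g_2)$.

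Monoidality of the Satake functor identifies both $m_!\cS$ and $m'_!\cS$ with $\epsilon^*\cS_{V\boxtimes V^\vee}$. Comparing the two identifications gives an automorphism $a$ of the sheaf $\mathscr H_{\{1,2\}}^{1,0}(V\boxtimes V^\vee)$. Over the diagonal, $a$ is the isomorphism $\Tr(K_{V^\vee}K_V)\cong\Tr(K_VK_{V^\vee})$ in degree zero. Hence $(K_V)_\#=\mathrm{ev}\circ a\circ\mathrm{coev}$.

As the sheaf is constant on $\wt\BB^2$, we may compute $a$ over $\cU^\circ_{\{1,2\}}$, where $m$ and $m'$ are isomorphisms. Identify $\cE'$ with $\cE$ away from the legs by $g_2$. Then $g_1g_2$ becomes $s=g_2g_1$. The extension $\cE'$ becomes $L_1$ at $D_1$ and $sL_2$ at $D_2$. So $m'm^{-1}$ is the action of $(1,s)$, with the identification of local Hecke data used in Proposition \ref{Wtilde}.

The two identifications of sheaves differ from this action by a sign. Indeed, the commutativity constraint of the Satake category is the geometric one multiplied by $(-1)^{|V||V^\vee|}$; see \cite[\S VI.9]{FS}. Thus $a=(-1)^{|V|}(1,s)$, which proves the first assertion.

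For the second, restrict $\mathcal N$ to the diagonal. Let $\mathcal N_0$ and $\mathcal N_1$ be the closed substacks where $g_2g_1$, respectively $g_1g_2$, is an isomorphism everywhere. They map to $\cM$ by $m$ and by $m'$. By adjunction, the unit is induced by a map to $\cS$ from a complex supported on $\mathcal N_0$. The counit is induced by a map from $\cS$ to a complex supported on $\mathcal N_1$.

The automorphisms $g_2g_1$ and $g_1g_2$ are conjugate away from the leg, so they have the same invariants. If $\Omega$ and $\Omega'$ are disjoint open and closed subsets of $\fc(F)$, then the part of $\mathcal N_0$ over $\Omega$ and the part of $\mathcal N_1$ over $\Omega'$ are disjoint closed substacks. A map between complexes with disjoint closed supports is zero. Hence $1_{\Omega'}(K_V)_\#1_\Omega=0$, and the assertion follows.
\end{proof}

\subsection{Stable functionals}

Let $\Omega\subset\fc(F)$ be a compact open set of elliptic points. The preimage of $\Omega$ in $\cM$ lies in $\cM^{\mathrm{ss}}$. To see this, take any class $b'\in B(G)$. The automorphism group of the associated bundle is an extension of $G_{b'}(F)$ by a unipotent group \cite[Proposition III.5.1]{FS}, and the invariants of an automorphism are those of its image in $G_{b'}(F)$. If $b'$ is not basic, then $G_{b'}$ is an inner form of a proper Levi subgroup, so these invariants are not elliptic.

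Thus $1_\Omega H=\bigoplus_b1_\Omega\,\cI(G_b,\Lambda)$, and we can define
\[\mu_\Omega:H\to\Lambda,\qquad\mu_\Omega(h)=\sum_b\int_{G_b}(1_\Omega h)_b .\]

\begin{prop}\label{eigen}
For all $h\in H$ we have $\mu_\Omega(\tau_Vh)=\dim V\cdot\mu_\Omega(h)$.
\end{prop}

\begin{proof}
A complex $A$ on $\Bun_G$ is a $1$-morphism $P_A$ from $\Bun_G$ to the point. It has a right adjoint when $A$ is universally locally acyclic \cite[\S IV.2.3]{FS}.

On a basic stratum, such an $A$ is an admissible complex of representations of $G_b$. There the unit of the adjunction is the map sending a test function to the operator it defines, and the counit is the trace pairing. So the restriction of $(P_A)_\#$ to $\cI(G_b,\Lambda)$ is the trace distribution of that complex, up to $g\mapsto g^{-1}$; compare \cite[\S4.4]{HKW}. The constant sheaf is universally locally acyclic, because $\Bun_G$ is cohomologically smooth. Hence
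\[\mu_\Omega(h)=(P_\Lambda)_\#(1_\Omega h).\]

We have $P_\Lambda K_V=P_A$, where $A$ is the pushforward of $\cS_V$ from the Hecke stack to $\Bun_G$. The stalks of $A$ are $R\Gamma(\mathrm{Gr}_G,\cS_V)$. The cohomology modules are free, have total rank $\dim V$, and lie in degrees of parity $|V|$ \cite[\S VI.7]{FS}. The group $G_b$ acts on them through the connected group $L^+G$, hence trivially. So on $\cI(G_b,\Lambda)$ the functional $(P_A)_\#$ is $(-1)^{|V|}\dim V$ times integration over $G_b$. By Lemma \ref{tau},
\[\mu_\Omega(\tau_Vh)=(-1)^{|V|}(P_\Lambda)_\#(K_V)_\#(1_\Omega h)=(-1)^{|V|}(P_A)_\#(1_\Omega h)=\dim V\cdot\mu_\Omega(h).\qedhere\]
\end{proof}

Now fix an excursion datum for $W_{F_r}$ defined over $\cO$. Let $\mathbf Z_r$ and $\mathbf Z$ be the elements of $\mathscr E$ obtained by applying $\iota_r$ and $\iota_1$, respectively, to its elements $w_i$.

\begin{cor}\label{nilp}
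There are integers $N\ge1$ and $m\ge0$, independent of $n$ and $\Omega$, such that
\[\ell^m\mu_\Omega\bigl((\mathbf Z_r-\mathbf Z)^Nh\bigr)=0\qquad\text{for all }h\in H.\]
\end{cor}

\begin{proof}
Let $\mathfrak m\subset\mathscr E$ be the ideal generated by all $\tau_V-\dim V$. By Proposition \ref{eigen}, $\mu_\Omega$ kills $\mathfrak mH$. So it suffices to show that $\mathbf Z_r-\mathbf Z$ is nilpotent in $(\mathscr E/\mathfrak m)[1/\ell]$. We show that it vanishes at every point of this ring with values in an algebraically closed field $k$.

The algebraic part of \cite[Proposition 11.7]{Laf18} applies to any abstract group. It shows that such a point comes from a homomorphism $\lambda:\wt W\to\hG(k)\rtimes Q$ over $Q$ whose image has reductive Zariski closure. The element $\lambda(s)\in\hG(k)$ has trace $\dim V$ on every $V$. Taking exterior powers of a faithful representation, we see that it is unipotent.

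The element $\lambda(s)$ is also central in the Zariski closure of the image. A central unipotent element of a reductive group in characteristic zero is trivial, so $\lambda(s)=1$. By \eqref{defect}, $\lambda\circ\iota_r$ is then the restriction of $\lambda\circ\iota_1$. Hence $\mathbf Z_r-\mathbf Z$ vanishes at the point.
\end{proof}

\section{Proof in the cuspidal case}\label{s:end}

We now prove Proposition \ref{key}. After rescaling and enlarging $\cO$, we may assume that the datum of $Z_r$ is defined over $\cO$ and that $\phi$ takes values in $\cO$. Take $N$ and $m$ from Corollary \ref{nilp}.

The functions $\phi_k=Z_r^k*\phi$, for $0\le k\le N$, are cuspidal and $\cO$-valued. All strongly regular twisted orbital integrals of $\phi_k-1_c\phi_k$ vanish. By Theorem \ref{HA}(b) this difference is zero in $\cI(G_r)$. So there is an integer $m'$ such that $\ell^{m'}$ kills these finitely many differences in $\cI(G_r,\cO)$. Define
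\[h=(h_b)_b=\sum_{k=0}^N\binom Nk(-Z)^{N-k}*\kappa(1_c\phi_k)\ \in\ \bigoplus_b\cI(G_b,\cO),\]
where $Z$ acts on the summand of $b$ through $\Psi_{G_b}$.

Write brackets for images in $H$. Lemma \ref{exc}(b) and Proposition \ref{Wtilde} give
\[\ell^{m'}\mathbf Z_r^k[\phi]=\ell^{m'}[\phi_k]=\ell^{m'}[\kappa(1_c\phi_k)].\]
They also show that $\mathbf Z$ acts on classes coming from $\cI(G_b,\Lambda)$ by convolution with $Z$. Since $\mathbf Z_r$ and $\mathbf Z$ commute,
\[\ell^{m'}[h]=\ell^{m'}(\mathbf Z_r-\mathbf Z)^N[\phi].\]
By Corollary \ref{nilp}, the element $\ell^{m+m'}\sum_b\int_{G_b}1_\Omega h_b$ of $\cO$ is divisible by $\ell^n$. This holds for every $n$, so
\begin{equation}\label{van}
\sum_b\int_{G_b}1_\Omega h_b=0
\end{equation}
for every compact open set $\Omega$ of elliptic points.

Now pass to complex coefficients. Take $\Omega$ to be a small neighborhood of an elliptic point $c$. By the Weyl integration formula, the left side of \eqref{van} is a positive multiple of $\sum_b\SO_c(h_b)$. So this sum vanishes at elliptic $c$. It also vanishes at the other strongly regular $c$, because $\kappa$ and the Bernstein center preserve cuspidality. Therefore
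\[\sum_b\bt_b(h_b)=0\qquad\text{in }\mathcal{SI}(G).\]

Apply a stable tempered virtual character $\Theta$ with parameter $\lambda$. By Theorem \ref{Hansen}, each $\Theta\circ\bt_b$ has parameter $\lambda$. Using Lemma \ref{kappa}, we obtain
\[0=\sum_{k=0}^N\binom Nk(-Z(\lambda))^{N-k}\,\Theta(\bt(\phi_k))=(\Theta\circ\bt)\bigl((Z_r-Z(\lambda))^N*\phi\bigr).\]
This proves Proposition \ref{key} for every quasi-split group. By Lemma \ref{reduction}, Theorem \ref{main} follows.\qed

\section{Principal series blocks}\label{s:ps}

In this section $F_r/F$ is any cyclic extension. The only results used from earlier sections are those of Theorem \ref{HA}.

\begin{proof}[Proof of Theorem \ref{ps}]
We first construct a unit pair. By Bernstein's second adjointness theorem, the functor $\Pi\mapsto\Pi_U^{\chi_r}$ is represented by the finitely generated projective module
\[P=i_{\bar B_r}^{G_r}\bigl(\text{c-Ind}_{{}^0T_r}^{T_r}\chi_r\bigr).\]
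Since $B_r$ and $\chi_r$ are $\theta$-stable, $P$ is canonically isomorphic to its $\theta$-twist. Write $P$ as a direct summand of $(\cH(G_r)e_K)^k$, where $e_K$ is the idempotent of a $\theta$-stable compact open subgroup $K$.

Then $\Pi_U^{\chi_r}$ is functorially a summand of $(\Pi^K)^k$. The action of $I_\theta$ on this summand, extended by zero, has the form $\Pi(a)I_\theta$ for a matrix $a$ over $e_K\cH(G_r)e_K$ that does not depend on $\Pi$. The sum of the diagonal entries of $a$ is the required $e_r$. The same construction without $\theta$, summed over $\Sigma$, gives $e$.

Next let $\Theta=\sum a_\pi\Theta_\pi$ be one of the stable virtual characters in Theorem \ref{HA}(d). By parts (a) and (e), $\Theta\circ\bt$ is a finite sum $\sum a_\Pi\Theta_{\Pi\theta}$ of twisted characters of irreducible representations, and this sum equals $\Theta\circ\mathscr N$ as a function.

Decompose the normalized Jacquet modules $r_B\pi$ and $r_B\Pi$ into generalized eigenspaces. This gives finite expansions
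\[\sum_\pi a_\pi\tr(y\mid r_B\pi)=\sum_\xi c(\xi)\xi(y),\qquad
\sum_\Pi a_\Pi\tr(yI_\theta\mid r_B\Pi)=\sum_{\xi'}c_r(\xi')\xi'(y)\]
over characters of $T$ and of $T_r$, respectively.

Suppose that $y\in T_r$ and that $N_ry$ strictly contracts $U$. Then $N_ry$ is strongly regular. By Casselman's theorem \cite{Cas77} and its twisted form \cite{Rog88}, the characters at $N_ry$ and at $y$ equal those of the unnormalized Jacquet modules. As $\delta_{B_r}(y)=\delta_B(N_ry)$, we get
\[\sum_{\xi'}c_r(\xi')\xi'(y)=\sum_\xi c(\xi)\xi(N_ry).\]
Such elements $y$ form a semigroup that generates $T_r$. Linear independence of characters therefore gives
\[c_r(\xi')=\sum_{\xi\circ N_r=\xi'}c(\xi).\]

If $\xi'$ occurs in $r_B\Pi$, then $Z_r$ acts on $\Pi$ by $Z_r(i_{B_r}^{G_r}\xi')$, and similarly for $Z$ and $\pi$. By \eqref{unit},
\[(\Theta\circ\bt)(Z_r*e_r)=\sum_{\xi'|_{{}^0T_r}=\chi_r}c_r(\xi')\,Z_r(i_{B_r}^{G_r}\xi')
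=\sum_{\xi|_{{}^0T}\in\Sigma}c(\xi)\,Z(i_B^G\xi)=\Theta(Z*e).\]
Theorem \ref{HA}(d) now shows that $Z_r*e_r$ and $Z*e$ are associated.
\end{proof}

We end by recovering the theorem of \cite{Li26}. If $G$ and $F_r/F$ are unramified, then $N_r:{}^0T_r\to{}^0T$ is surjective, so $\Sigma=\{\chi\}$. Let $(J,\rho)$ be a cover of $({}^0T,\chi)$ and $(J_r,\rho_r)$ a $\theta$-stable cover of $({}^0T_r,\chi_r)$, such as the types built in \cite{Li26}. The projection $\Pi^{\rho_r}\to\Pi_U^{\chi_r}$ is an isomorphism by \cite[Theorem 7.9]{BK98}, and it commutes with $I_\theta$. The corresponding statement holds for $(J,\rho)$. So the idempotents $(e_{\rho_r},e_\rho)$ form a unit pair.

Every central element of $\cH(G_r,\rho_r)$ has the form $Z_r*e_{\rho_r}$, and its base change is $Z*e_\rho$ with $Z$ as in Theorem \ref{ps}. That theorem says that these two functions are associated.

\begin{thebibliography}{DHKZ26}
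\bibitem[Art93]{Art93} J. Arthur, On elliptic tempered characters, Acta Math. 171 (1993).
\bibitem[Art96]{Art96} J. Arthur, On local character relations, Selecta Math. 2 (1996).
\bibitem[BI26]{BI26} S. Bartling and K. Ito, Close fields, affine Springer fibers and fundamental lemmas, arXiv:2603.18574.
\bibitem[BZN]{BZN} D. Ben-Zvi and D. Nadler, Nonlinear traces, arXiv:1305.7175.
\bibitem[BK98]{BK98} C. Bushnell and P. Kutzko, Smooth representations of reductive $p$-adic groups: structure theory via types, Proc. London Math. Soc. 77 (1998).
\bibitem[Cas77]{Cas77} W. Casselman, Characters and Jacquet modules, Math. Ann. 230 (1977).
\bibitem[Clo90]{Clo90} L. Clozel, The fundamental lemma for stable base change, Duke Math. J. 61 (1990).
\bibitem[CF26]{CF26} S. Cotner and T. Feng, Local Langlands functoriality for Yu's supercuspidals II: Fargues--Scholze's parametrization, arXiv:2609.16387.
\bibitem[DHKZ26]{DHKZ26} P. Daniels, P. van Hoften, D. Kim and M. Zhang, Igusa stacks and the cohomology of Shimura varieties II, arXiv:2603.24921.
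\bibitem[DHKM]{DHKM} J.-F. Dat, D. Helm, R. Kurinczuk and G. Moss, Moduli of Langlands parameters, arXiv:2009.06708.
\bibitem[FS]{FS} L. Fargues and P. Scholze, Geometrization of the local Langlands correspondence, arXiv:2102.13459.
\bibitem[Fen]{Fen} T. Feng, Modular functoriality in the local Langlands correspondence, preprint.
\bibitem[Fu]{Fu} C. Fu, Stability of elliptic Fargues--Scholze $L$-packets, arXiv:2501.00652.
\bibitem[GKRV]{GKRV} D. Gaitsgory, D. Kazhdan, N. Rozenblyum and Y. Varshavsky, A toy model for the Drinfeld--Lafforgue shtuka construction, Indag. Math. 33 (2022).
\bibitem[GHW]{GHW} D. Gulotta, D. Hansen and J. Weinstein, An enhanced six-functor formalism for diamonds and v-stacks, arXiv:2202.12467.
\bibitem[Hai09]{Hai09} T. Haines, The base change fundamental lemma for central elements in parahoric Hecke algebras, Duke Math. J. 149 (2009).
\bibitem[Hai12]{Hai12} T. Haines, Base change for Bernstein centers of depth zero principal series blocks, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).
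\bibitem[Hai14]{Hai14} T. Haines, The stable Bernstein center and test functions for Shimura varieties, in Automorphic forms and Galois representations, vol. 2, Cambridge Univ. Press, 2014.
\bibitem[Han26]{Han26} D. Hansen, Excursion operators and the stable Bernstein center, preprint, 2026.
\bibitem[HKW]{HKW} D. Hansen, T. Kaletha and J. Weinstein, On the Kottwitz conjecture for local shtuka spaces, Forum Math. Pi 10 (2022).
\bibitem[HL17]{HL17} G. Henniart and B. Lemaire, Repr\'esentations des espaces tordus sur un groupe r\'eductif connexe $p$-adique, Ast\'erisque 386 (2017).
\bibitem[HM]{HM} C. Heyer and L. Mann, 6-functor formalisms and smooth representations, arXiv:2410.13038.
\bibitem[Hir04]{Hir04} K. Hiraga, On functoriality of Zelevinski involutions, Compos. Math. 140 (2004).
\bibitem[Jia26]{Jia26} W. Jiang, Base change fundamental lemma for central elements in depth-zero Hecke algebras over local function fields, arXiv:2607.10073.
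\bibitem[Kaz86]{Kaz86} D. Kazhdan, Cuspidal geometry of $p$-adic groups, J. Analyse Math. 47 (1986).
\bibitem[KV]{KV} D. Kazhdan and Y. Varshavsky, Endoscopic decomposition of elliptic Fargues--Scholze $L$-packets, arXiv:2503.00621.
\bibitem[Kot86]{Kot86} R. Kottwitz, Base change for unit elements of Hecke algebras, Compositio Math. 60 (1986).
\bibitem[KR00]{KR00} R. Kottwitz and J. Rogawski, The distributions in the invariant trace formula are supported on characters, Canad. J. Math. 52 (2000).
\bibitem[Lab90]{Lab90} J.-P. Labesse, Fonctions \'el\'ementaires et lemme fondamental pour le changement de base stable, Duke Math. J. 61 (1990).
\bibitem[Lab99]{Lab99} J.-P. Labesse, Cohomologie, stabilisation et changement de base, Ast\'erisque 257 (1999).
\bibitem[Laf18]{Laf18} V. Lafforgue, Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale, J. Amer. Math. Soc. 31 (2018).
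\bibitem[Li26]{Li26} S. Li, Base change fundamental lemma for Bernstein centers of principal series blocks, arXiv:2602.12336.
\bibitem[MW16]{MW16} C. M\oe glin and J.-L. Waldspurger, Stabilisation de la formule des traces tordue, Progr. Math. 316--317, Birkh\"auser, 2016.
\bibitem[MW18]{MW18} C. M\oe glin and J.-L. Waldspurger, La formule des traces locale tordue, Mem. Amer. Math. Soc. 251 (2018).
\bibitem[Rog88]{Rog88} J. Rogawski, Trace Paley--Wiener theorem in the twisted case, Trans. Amer. Math. Soc. 309 (1988).
\bibitem[Sch13]{Sch13} P. Scholze, The Langlands--Kottwitz approach for some simple Shimura varieties, Invent. Math. 192 (2013).
\bibitem[Sch17]{Sch17} P. Scholze, \'Etale cohomology of diamonds, arXiv:1709.07343.
\bibitem[Wal97]{Wal97} J.-L. Waldspurger, Le lemme fondamental implique le transfert, Compositio Math. 105 (1997).
\bibitem[Xu17]{Xu17} B. Xu, On the cuspidal support of discrete series for $p$-adic quasisplit $Sp(N)$ and $SO(N)$, arXiv:1504.08364.
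\end{thebibliography}

\end{document}
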